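# The approximation theorem for $L^2$-Betti numbers of complex projective varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective variety of any dimension. We show that the $L^2$-Betti numbers of a Galois cover of $X$ depend continuously on the cover. Thus Lück's Approximation Conjecture holds for $X$ with no assumption on the deck groups. It follows that the density of small nonzero eigenvalues of the Laplacian tends to zero uniformly over all Galois covers. The main step is a vanishing theorem at the generic point for $L^2$-cohomology with coefficients in a variation of Hodge structure.

## 1. Introduction

### 1.1. Motivation

We start from a theorem of Budur, Liu and Wang.

**Theorem 1.1** [BLW]. *Let $X$ be a compact Kähler manifold and $X^\phi$ the cover defined by an epimorphism $\phi:\pi_1(X)\to\mathbb Z$. The deck transformation acts semi-simply on the torsion part of the $\mathbb C[t^{\pm1}]$-module $H_i(X^\phi,\mathbb C)$, and its eigenvalues are roots of unity.*

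This is a statement about small eigenvalues of the Laplacian. A Jordan block of size $s$ with eigenvalue of modulus one contributes about $\lambda^{1/(2s)}$ to the spectral density of $X^\phi$ in the interval $(0,\lambda]$.

In this form the question makes sense for any deck group. For a general finite complex the density can decay more slowly than every power of $\lambda$ [Gra]. The basic problem is whether it decays uniformly in the cover. This is the problem of approximating $L^2$-Betti numbers, and we solve it for projective varieties.

### 1.2. Galois covers

Let $X$ be a connected finite CW-complex and $\phi:\pi_1(X)\to\Gamma$ a homomorphism to a countable group. Denote by $X^\phi$ the associated $\Gamma$-cover and by $\mathcal L^\phi$ the local system with stalk $\ell^2\Gamma$. The $L^2$-Betti numbers are
$$b_i(X,\phi)=\dim_\Gamma H^i(X,\mathcal L^\phi),$$
where $\dim_\Gamma$ is the von Neumann dimension [L2]. Replacing $\Gamma$ by the image of $\phi$ does not change them.

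More generally, a *tracial representation* is a homomorphism $\rho$ from $\pi_1(X)$ to the unitary group of a von Neumann algebra $\mathcal M$ with a faithful normal tracial state. We put $b_i(X,\rho)=\dim_{\mathcal M}H^i(X,L^2\mathcal M)$.

**Definition 1.2.** A sequence of tracial representations *converges* to $\phi$, written $\rho_\nu\to\phi$, if for each $g\in\pi_1(X)$:

1. if $\phi(g)=1$, then $\rho_\nu(g)=1$ for $\nu$ large;
2. if $\phi(g)\ne1$, then $\operatorname{tr}\rho_\nu(g)\to0$.

**Example 1.3.** If $N_1\supset N_2\supset\cdots$ are normal subgroups of $\Gamma$ with trivial intersection, then the maps $\pi_1(X)\to\Gamma/N_\nu$ converge to $\phi$. Lück's Approximation Conjecture [L2, Chapter 13] asserts that the $L^2$-Betti numbers converge in this case. Other examples are convergent sequences of marked quotients of $\pi_1(X)$, and finite-dimensional unitary representations of $\Gamma$ whose normalized characters tend to the regular character.

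### 1.3. Projective varieties

Our main result is the following.

**Theorem 1.4.** *Let $X$ be a smooth connected complex projective variety and let $\rho_\nu\to\phi$. Then for every $i$,*
$$\lim_{\nu\to\infty}b_i(X,\rho_\nu)=b_i(X,\phi).$$
*The same holds for the intersection cohomology of any irreducible projective variety.*

Fix a triangulation of $X$. Let $F_i^\phi(\lambda)$ be the $\Gamma$-dimension of the spectral subspace for $(0,\lambda]$ of the Laplacian on $\ell^2$-cochains of degree $i$ on $X^\phi$.

**Corollary 1.5.** *For $X$ smooth and projective, $\lim_{\lambda\to0}\sup_\phi F_i^\phi(\lambda)=0$, the supremum being over all Galois covers of $X$.*

**Remark 1.6.** For arbitrary finite complexes, approximation was proved by Lück [L1] for finite quotients. It was extended by Schick [Sch], Elek–Szabó [ES] and Jaikin-Zapirain [Jai], and is known for sofic quotients. Farber [Far] treated unitary representations under arithmetic hypotheses. These results rest on lower bounds for determinants of integer matrices. That method cannot cover all groups: by recent preprints, the Determinant Conjecture is false [OAI], and even torsion-free hyperbolic groups can be non-sofic (see [LM]). Our proof uses Hodge theory instead. It gives no rate in Corollary 1.5, and it does not treat non-projective Kähler manifolds.

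### 1.4. Generically large covers

Let $S$ be smooth and projective. Following Kollár [Kol], call $\phi:\pi_1(S)\to\Gamma$ *generically large* if no positive-dimensional irreducible compact analytic subset of $S^\phi$ meets the fibre over a very general point of $S$. We deduce Theorem 1.4 from our second result.

**Theorem 1.7.** *Let $\phi$ be generically large. Let $\mathbb V$ be a polarizable rational variation of Hodge structure, with quasi-unipotent local monodromy, on the complement $U_0$ of a simple normal crossing divisor $Z_0\subset S$. Let $P=IC(\mathbb V_{\mathbb C})$, normalized to be perverse. For any $i<0$ and $\delta>0$ there is a dense Zariski open set $U\subset U_0$ such that*
$$\dim_\Gamma\operatorname{Im}\big(H^i(S,P\otimes\mathcal L^\phi)\to H^i(U,P\otimes\mathcal L^\phi)\big)\le\delta .$$

The closest earlier results are the vanishing theorems of Green–Lazarsfeld [GL] and Di Cerbo–Lombardi [DL] for abelian covers, of Gromov [Gro] for Kähler hyperbolic manifolds, and of Deng–Wang [DW] for generically large linear representations.

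The proof follows the pattern of the Castelnuovo–Severi inequality. Classes that survive on $U$ give a correspondence on $(S^\phi\times S^\phi)/\Gamma$ whose intersection number with the diagonal is their dimension. We bound this number by the Hodge–Riemann relations on a blow-up of the diagonal, using a polarization that is very small on one factor.

### 1.5. Application

Atiyah's integrality conjecture passes to limits for projective varieties.

**Corollary 1.8.** *Let $\Gamma$ be a limit, in the space of marked groups, of torsion-free groups satisfying the strong Atiyah conjecture. Then every $\Gamma$-cover of a smooth projective variety has integral $L^2$-Betti numbers.*

According to the preprint [BMM], all torsion-free hyperbolic groups satisfy that conjecture, so the corollary applies to their limits.

*Convention:* Coefficients are complex. The operator $dd^c$ is normalized so that $dd^c\log|z|^2$ is the Dirac mass.

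## 2. Preliminaries

### 2.1. Ranks of differentials

Let $S$ be a connected projective variety, and fix $\rho_\nu\to\phi$ on $\pi=\pi_1(S)$. Let $K$ be a constructible complex on $S$. Using a triangulation, the compactly supported cochains of $K$ on the universal cover are represented by a bounded complex $(C(K),d_K)$ of finitely generated free $\mathbb C\pi$-modules. This complex is functorial up to homotopy and computes the cohomology of $K$ twisted by any local system.

For a matrix $A$ over $\mathbb C\pi$, the moments of $\rho_\nu(A^*A)$ converge to those of $\phi(A^*A)$. Weak convergence of spectral measures gives Kazhdan's inequality
$$\liminf_\nu \operatorname{rk}_{\rho_\nu}A\ \ge\ \operatorname{rk}_\phi A. \tag{1}$$

Call $K$ *good* if $b_i(K,\rho_\nu)\to b_i(K,\phi)$ for all $i$. Equivalently, the ranks of all the $d^i_K$ converge. By (1), a direct sum is good if and only if its summands are.

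If $g:Y\to S$ is a morphism with $Y$ smooth and projective, call $Y$ good if $Rg_*\mathbb C_Y$ is. If $f:Y'\to Y$ is a surjection of smooth projective varieties, then $\mathbb C_Y$ is a direct summand of $Rf_*\mathbb C_{Y'}$. So $Y$ is good whenever $Y'$ is.

**Proposition 2.1.** *Let $f:Q\to K$ be a morphism with $Q$ good. If the cokernel of $H^i(S,Q\otimes\mathcal L^\phi)\to H^i(S,K\otimes\mathcal L^\phi)$ has dimension at most $\delta$, then*
$$\limsup_\nu\operatorname{rk}_{\rho_\nu}d^i_K\le\operatorname{rk}_\phi d^i_K+\delta.$$

*Proof.* For any tracial representation, the dimension of the cokernel is
$$\operatorname{rank}C^i(K)-\operatorname{rk}d_K^i-\operatorname{rk}\begin{pmatrix}d_Q^i&0\\ f&d_K^{i-1}\end{pmatrix}+\operatorname{rk}d_Q^i .$$
This number is non-negative for $\rho_\nu$ and at most $\delta$ for $\phi$. The last term converges. Now apply (1) to the block matrix. ∎

### 2.2. Formality and the Gysin map

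The following is contained in Dingoyan's $\ell^2$ mixed Hodge theory [Din]. We recall the argument.

**Proposition 2.2.** *Let $Y$ be smooth and projective and $D=\bigcup D_a$ a simple normal crossing divisor. Up to a module of dimension zero, the kernel of $H^k(Y,\mathcal L^\phi)\to H^k(Y\setminus D,\mathcal L^\phi)$ is the Gysin image of $\bigoplus_aH^{k-2}(D_a,\mathcal L^\phi)$.*

*Proof.* By Poincaré duality, we must show that the restrictions from $Y$ to $D$ and from $Y$ to $\coprod D_a$ have the same rank. We work in the abelian category of modules over the von Neumann algebra of $\Gamma$, modulo those of dimension zero.

Let $M$ be $Y$ or an intersection of some $D_a$. Its cohomology is computed by the complex $\mathcal A(M)$ of forms on $M^\phi$ with all derivatives in $L^2$. On the complement of the harmonic forms the Laplacian is injective. Its cokernel there is a quotient of the spectral subspace for $(0,\lambda]$, for every $\lambda>0$, so it has dimension zero.

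Hence the Green operator exists in our category, and the $dd^c$-lemma holds. As in [DGMS], we get quasi-isomorphisms
$$(\mathcal A(M),d)\leftarrow(\ker d^c,d)\to(H_{d^c},0),$$
compatible with restrictions. Apply them to $Y$ and to the Mayer–Vietoris double complex of $D$. It follows that $H^k(Y)$ maps into a summand of $H^k(D)$ which injects into $\bigoplus H^k(D_a)$. ∎

### 2.3. Finite cover

**Proposition 2.3.** *Let $S$ be smooth and projective, and suppose $\phi$ is not generically large. There are smooth connected projective varieties $S'$ and $T$ with $\dim T<\dim S$, a surjection $a:S'\to S$, and morphisms $b:S'\to T$ and $c:T\to S$, such that $\phi\circ a_*=\phi\circ(cb)_*$.*

*Proof.* By the theorem of Campana and Kollár [Cam, Kol], some dense open set $S^\circ\subset S$ has a smooth projective morphism $S^\circ\to B$ with connected positive-dimensional fibres, whose fundamental groups have finite image under $\phi$.

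Choose an irreducible locally closed $T^\circ\subset S^\circ$ that is étale over $B$. The fibre bundle $S^\circ\times_BT^\circ\to T^\circ$ has a diagonal section. The two projections to $S$ give two homomorphisms from its fundamental group to $\Gamma$. They agree on the fundamental group of the section and on a finite-index subgroup of that of the fibre. So they agree on a subgroup of finite index.

Take for $T$ and $S'$ suitable smooth compactifications of $T^\circ$ and of the corresponding finite cover. The equality persists, because the fundamental group of a dense Zariski open subset of $S'$ surjects onto $\pi_1(S')$. ∎

## 3. Hodge norms and Kähler forms

Let $M$ be a complex manifold of dimension $2m$. Let $\mathbb W$ be a complex variation of Hodge structure of weight zero on $M$, polarized by a flat Hermitian form $\mathsf S$ which is positive on $\mathbb W^{0,0}$. For a complete Kähler form $\Omega$, let $\bar H^k$ be the reduced $L^2$-cohomology with values in $\mathbb W$. Write $\|x\|_\Omega$ for the norm of the harmonic representative of a class $x$.

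The Kähler identities hold [Zuc], so $\bar H^*$ has Hodge and Lefschetz decompositions and satisfies the Hodge–Riemann relations. The space $\bar H^*$ depends only on the quasi-isometry class of $\Omega$. So does its Hodge decomposition, since $\bar H^{p,q}$ consists of the classes of closed $L^2$-forms of total type $(p,q)$. Bounded closed forms act on $\bar H^*$.

On $\bar H^{2m}$ put $\mathsf Q(x,y)=\int_M\mathsf S(x,y)$. For $x\in\bar H^{m,m}$ we have
$$|\mathsf Q(x,x)|\le\|x\|^2_\Omega,\qquad (-1)^m\mathsf Q(x,x)\ge-C_m\|\Omega x\|^2_\Omega . \tag{2}$$
For the second inequality, note that $(-1)^m\mathsf Q$ is non-negative on the primitive part of $x$, and that the norm of the remaining part is bounded by a multiple of $\|\Omega x\|_\Omega$.

The next proposition is a form of Griffiths' curvature computation.

**Proposition 3.1.** *Let $\Omega,\theta$ be closed real $(1,1)$-forms, and put $\Omega_t=\Omega+t\theta$. Assume that $\Omega\ge0$, that $\Omega_2\ge0$, and that $\Omega_1$ is a complete Kähler form. If $x\in\bar H^*$ satisfies $\theta x=0$, then*
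$$\|x\|^2_{\Omega_1}\le e^{2m}\|x\|^2_{\Omega_t}\qquad(0<t\le1).$$

*Proof.* We have $-\Omega_1\le\theta\le\Omega_1$. So the $\Omega_t$ are mutually quasi-isometric and give a smooth family of inner products on $\bar H^*$. Let $\Theta$ be multiplication by $\theta$, let $\Lambda$ be the adjoint of multiplication by $\Omega_t$, and put $N=[\Lambda,\Theta]$.

Diagonalizing $\theta$ at a point, and using that $\Lambda$ commutes with harmonic projection, we get
$$\tfrac d{dt}\langle x,y\rangle=\langle Nx,y\rangle,\qquad[\Lambda,N]=-2\Theta^*.$$
Differentiating $\langle\Lambda x,y\rangle=\langle x,\Omega_ty\rangle$ gives $\dot\Lambda=[\Lambda,N]+\Theta^*=-\Theta^*$. Hence $\dot N=[\Theta,\Theta^*]$.

Put $f(t)=\|x\|^2_{\Omega_t}$. Since $\Theta x=0$,
$$f'=\langle Nx,x\rangle,\qquad f''=\|Nx\|^2+\|\Theta^*x\|^2 .$$
So $\log f$ is convex if $x\ne0$. At $t=1$ we have $|(\log f)'|\le\|N\|\le2m$, and the claim follows. ∎

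**Proposition 3.2.** *Let $H$ be a complete Kähler form, and let $\omega$ be a closed $(1,1)$-form of rank at most $m$ with $0\le\omega\le H$. For $x\in\bar H^{2m+2}$ and $A\ge0$,*
$$\|x\|^2_{H+A\omega}\le(1+A)^{m-1}\|x\|^2_H .$$

*Proof.* At a point, the eigenvalues of $H+A\omega$ relative to $H$ are $a_1,\dots,a_m\in[1,1+A]$ and $m$ eigenvalues equal to $1$. The $L^2$-density of a monomial form gets multiplied by $\prod_{i\le m}a_i^{1-n_i}$, where $n_i$ is its degree in $dz_i,d\bar z_i$. In degree $2m+2$, some $n_i$ with $i\le m$ is positive. ∎

## 4. Generically large covers and the diagonal

In this section and the next, $S$ is smooth and projective of dimension $m\ge1$, and $\phi$ is surjective and generically large. In particular $\Gamma$ is infinite. Put
$$W=(S^\phi\times S^\phi)/\Gamma .$$
This is an infinite connected cover of $S\times S$ containing a compact diagonal $\Delta\cong S$. The fibres of both projections $p_1,p_2:W\to S$ are copies of $S^\phi$. The words "over $U$" will refer to $p_2$.

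Fix a sufficiently ample Hermitian line bundle $L$ on $S$ with curvature $\eta>0$, and put $\eta_i=p_i^*\eta$.

**Proposition 4.1.** *There is a constant $A_1$ with the following property. For every $\epsilon>0$ there are a coherent ideal $\mathfrak a\subset\mathcal O_W$ with compact zero set, an integer $d>0$, a compactly supported function $\psi_0$, and a dense Zariski open set $U\subset S$, such that:*

1. *on any smooth modification where $\mathfrak a$ is locally generated by a function $f$, the function $\psi_0-\frac1d\log|f|^2$ is smooth;*
2. *$\epsilon\eta_1+A_1\eta_2+dd^c\psi_0\ge0$;*
3. *$\mathfrak a\subset I_\Delta^d$, and over $U$ these ideals become equal on the blow-up of $\Delta$.*

The point is that $A_1$ is independent of $\epsilon$. That large covers have large local positivity goes back to Kollár [Kol]; see also [DD]. Differentiation in the parameter direction is the method of Ein–Küchle–Lazarsfeld [EKL].

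*Proof.* Let $\mathsf H(a,b)$ be the Hilbert space of $L^2$ holomorphic sections of $p_1^*L^a\otimes p_2^*L^b$, for $a,b\ge1$. By the choice of $L$ we may assume that $L$ is very ample, that $L\otimes K_S^{-1}$ is positive, and that $\Omega^1_S$ is a subsheaf of $L^{\oplus m}$. By Hörmander's estimate we may also assume that the Bergman function of each $\mathsf H(a,b)$ has a positive lower bound.

Let $V\subset\mathsf H(a,b)$ be closed and of finite codimension. Put $B_V=\sum|\sigma|^2$, summed over an orthonormal basis of $V$. This function and its gradient are bounded. It differs from the full Bergman function by a finite sum of terms that tend to zero at infinity. Hence *$B_V$ has a positive lower bound outside a compact set*. In particular the base locus of $V$ is compact.

*Step 1: separating jets.* Put $k=4m+1$. Let $y,y'$ be distinct points of a fibre $W_x=p_2^{-1}(x)$, with $p_1(y)$ and $p_1(y')$ very general. We claim that $\mathsf H(k,k)$ realizes arbitrary jets along $W_x$, of any order, simultaneously at $y$ and $y'$.

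Let $\mathfrak q\subset\mathcal O_W$ be the ideal defining these jets, and let $V\subset\mathsf H(1,2)$ consist of the sections in $\mathfrak q$. Then $V$ contains $\mathsf H(1,1)\cdot p_2^*H^0(L\otimes\mathfrak m_x)$. So its base locus is a compact analytic subset of $W_x$, in which $y$ and $y'$ are isolated.

Cut off local representatives of the jets, and solve the resulting $\bar\partial$-equation on the complete Kähler manifold $W$ with weight $B_V^{-2m}$ [Dem]. By Skoda's theorem $\mathcal J(\mathfrak q^{2m})\subset\mathfrak q$, so the solution lies in $\mathfrak q$ at $y$ and $y'$. This proves the claim.

*Step 2: counting conditions.* Put $n_i=\binom{i+m-1}{m-1}$ and $N_t=\sum_{i<t}n_i$. Choose $\varsigma>0$, depending only on $m$, such that
$$\varsigma N_{4j}<\min(2jn_j,\,N_j)\qquad\text{for all }j\ge1.$$
Choose $l$ so large that $h^0(L^{(l+5)j})\le(1+\varsigma)h^0(L^{(l-1)j})$ for all $j\geq1$. Let $j\ge k$ and $a=lj$.

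Let $V_t\subset\mathsf H(k,a)$ consist of the sections vanishing to order at least $t$ along $\Delta$. Taking leading terms embeds $V_i/V_{i+1}$ in $H^0(S,\operatorname{Sym}^i\Omega_S^1\otimes L^{a+k})$. Let $r_i\le n_i$ be the rank of the subsheaf it generates. This subsheaf embeds in $(L^{a+k+i})^{\oplus r_i}$. Therefore, for $t\le4j$,
$$\operatorname{codim}V_t\le h^0(L^{(l+5)j})\sum_{i<t}r_i .$$

Suppose $R\ne\Delta$ is a component of the base locus of $V_t$ which dominates the second factor. The fibres of $p_1|_R$ are compact, so generic largeness makes $p_1|_R$ generically finite. Thus $R$ has dimension $m$ and dominates both factors. Let $s$ be the order of vanishing of $V_t$ along $R$.

By Step 1 there are $N_t+N_s$ sections $\sigma_i\in\mathsf H(k,k)$ whose jets along a very general fibre, of order $<t$ at $\Delta$ and of order $<s$ at a point of $R$, are independent. They remain independent on nearby fibres. So if $\sum\sigma_i\,p_2^*f_i\in V_t$ with $f_i\in H^0(L^{a-k})$, then all $f_i$ vanish. This gives $\operatorname{codim}V_t\ge(N_t+N_s)h^0(L^{a-k})$, and hence
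$$N_t+N_s\le(1+\varsigma)\sum_{i<t}r_i. \tag{3}$$
The same argument gives (3) with $s=0$, whether or not such an $R$ exists.

Take first $t=4j$ and $s=0$. Then $\sum_{i<4j}(n_i-r_i)\le\varsigma N_{4j}$. So we can fix $t$ with $2j\le t<4j$ and
$$n_t-r_t<n_j .$$
For this $t$, inequality (3) gives $N_s\le\varsigma N_t<N_j$. Hence $s<j$ for every $R$ as above.

*Step 3: differentiating.* Let $\mathfrak a$ be the ideal generated by the derivatives of order at most $j$, in the second variable, of the sections in $V_t$. Put $d=t-j\geq j$. Then $\mathfrak a\subset I_\Delta^d$, and $\mathfrak a$ has compact zero set.

Each $R$ as above is generically transverse to the fibres of $p_1$ and has $s<j$. So $\mathfrak a$ does not vanish identically on $R$.

Having multiplicity greater than $j$ at a given point of $\mathbb P^{m-1}$ imposes $n_j$ independent conditions on forms of degree $t$. Since $n_t-r_t<n_j$, for general $x$ and every $v\in\mathbb P(T_xS)$, some leading term of $V_t$ has multiplicity at most $j$ at $v$. By Euler's formula, one of its derivatives of order exactly $j$ is nonzero at $v$. These two observations prove assertion 3.

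The sheaf of first-order differential operators on $L^b$ is, up to isomorphism, independent of $b\ge1$. Choose $c$ such that its twist by $L^c$ is globally generated. Composing $j$ generating sets, we obtain a finite tuple $\mathsf D$ of operators $L^a\to L^{a+cj}$ which generates all operators of order at most $j$.

Put $B=\sum|\mathsf D\sigma|^2$, summed over an orthonormal basis of $V_t$. Locally $B$ is the squared norm of a Hilbert-space-valued holomorphic section whose components generate $\mathfrak a$. Thus $\frac1d\log B$ has the singularities required in assertion 1, and
$$\tfrac kd\eta_1+(l+c)\eta_2+\tfrac1d\,dd^c\log B\ge0.$$
Outside a compact set, $\log B$ and its gradient are bounded. Let $\chi$ be a cut-off function equal to $1$ on a large compact set, with very small first and second derivatives. For $j$ large, $\psi_0=\frac1d\chi\log B$ satisfies assertions 1 and 2 with $A_1=l+c+1$. ∎

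## 5. Variations of Hodge structure and the Hodge–Riemann relations

We now prepare the proof of Theorem 1.7. By [Del], $\mathbb V_{\mathbb C}$ is a direct sum of polarized complex variations whose underlying local systems are irreducible. It suffices to treat one summand, which we again call $\mathbb V$.

Fix a Kähler form $\omega\ge\eta$ of Poincaré type on $U_0$, obtained from $2\eta$ by adding the usual $dd^c\log\log$ terms. Thus $\omega-2\eta$ is the differential of a bounded form. Put $\omega_i=p_i^*\omega$. On the preimage $W^\circ\subset W$ of $U_0\times U_0$ we have the variation $\mathbb W=p_1^*\mathbb V\otimes p_2^*\mathbb V^\vee$.

Let $0<\epsilon\le1$. Constants denoted by $C$ are independent of $\epsilon$ and of the parameter $A$ introduced below.

### 5.1. The metric

We first make a modification of $W$ that does not depend on $\epsilon$. Blow up $I_\Delta+p_2^*I_{Z_0}$. The strict transform of $\Delta$ has a smooth tubular neighbourhood $\mathcal N$ with local coordinates
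$$x_2,\qquad z=(x_1-x_2)/s(x_2),$$
where $s$ is a local equation of $Z_0$. Then blow up $\{z=0\}$, and call the exceptional divisor $E_0$. It is a $\mathbb P^{m-1}$-bundle over $S$. Fix $A_0\ge2A_1+2$ such that $A_0\eta-E_0$ is nef on $E_0$.

The identity of $\mathbb V$ extends to a flat section $\tau$ of $\mathbb W$ on $\mathcal N\cap W^\circ$. We normalize the polarization by $\mathsf S(\tau,\tau)=1$. The segment from $x_2$ to $x_1$ has Poincaré length at most $C|z|$, and the Higgs field is bounded in the Poincaré metric [GS]. Hence, in the Hodge metric,
$$|\tau|\le C,\qquad|\tau-\tau^{0,0}|\le C|z|. \tag{4}$$

Apply Proposition 4.1 with $\epsilon/4$, and shrink $U$ so that $U\subset U_0$. By Hironaka's theorem there is a smooth $W'\to W$, obtained by blowing up compact centres, with the following properties.

- It dominates the modification above, and over $U$ it is the blow-up of $\Delta$.
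- The ideal $\mathfrak a$ becomes $\mathcal O(-dD)$ for a $\mathbb Q$-divisor $D$.
- Let $M\subset W'$ be the preimage of $W^\circ$. Then $D$, the exceptional divisors and the boundary $W'\setminus M$ have simple normal crossings.
- Write $E_0$ also for its total transform, and put $D=E_0+D_1$ and $F=\min(E_0,D_1)$. Then $E_1:=E_0-F$ and $D_1-F$ have disjoint supports.

Here $D_1$ is effective, and $D=E_0=E_1$ over $U$.

Choose a compactly supported function $\psi_1$ with logarithmic poles along the exceptional divisors, and with additional $\log\log$ terms along those in the boundary. We choose it in the standard way, so that $\eta_1+\eta_2+dd^c\psi_1$ dominates a Kähler form on $W'$ and has Poincaré type along the latter divisors. Put
$$\psi=(1-c_1\gamma)\psi_0+\gamma\psi_1,$$
where $\gamma>0$ is very small and $c_1$ is chosen so that the coefficient of the pole over $U$ remains $1$.

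Let $\theta$ be the smooth extension of $dd^c\psi$ to $M$. Then $\frac12(\epsilon\omega_1+A_0\omega_2)+\theta>0$. Hence
$$H=\epsilon\omega_1+A_0\omega_2+\theta$$
is a complete Kähler form on $M$, and $H\ge\omega_2$. Every boundary component that meets $E_0$ is exceptional, so $H$ has Poincaré type near $E_0$.

### 5.2. The class of the exceptional divisor

Let $u$ be a function on $W'$ with the logarithmic singularities of $E_1$, constant outside a compact set. Let $\chi$ be a smooth function with $\chi(t)=t$ for $t\le-2$ and $\chi$ constant for $t\ge0$. For $r$ large, $-dd^c\chi(u+r)$ extends to a smooth form $e_1$ on $W'$. It is Poincaré dual to $E_1$ and supported in the preimage of $\mathcal N$. By (4), it defines a class
$$e=[e_1\tau]\in\bar H^2(M,\mathbb W),$$
which is independent of $r$.

**Proposition 5.1.** *If $\gamma$ is small enough, then:*

1. *$\left|\int_Me_1^2H^a\omega_2^b\right|\le C$ whenever $a+b=2m-2$;*
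2. *$e$ has type $(1,1)$, and $\|e\|_H\le C$.*

*Proof.* (1) The $\log\log$ terms contribute differentials of bounded forms, and the support of $e_1$ has finite volume. So these terms do not affect the integrals. On the support of $E_0$ we have $\eta_1=\eta_2=\eta$. Put $\ell=2(\epsilon+A_0)\eta$ and $h=\ell-D$. Letting $\gamma\to0$, it suffices to bound the intersection numbers $E_1^2h^a\ell^b$.

On the support of $E_0$ the classes $h$, $\ell$, $\ell-2E_0$ and $\xi=\ell-E_0$ are nef. So is
$$h_1=\xi-F=h+(D_1-F)=(\ell-2E_0)+E_1,$$
because no curve lies in both $D_1-F$ and $E_1$.

Put $I_a=E_0h_1^a\xi^{2m-1-a}$. The number $I_0$ is computed on the fixed modification, so $I_0\le C$. Since $-E_0=\xi-\ell$ and $0\le F\le E_0$, we have
$$I_a=I_{a-1}+F(\xi-\ell)h_1^{a-1}\xi^{2m-1-a}\le2I_{a-1}.$$
Hence all the $I_a$ are bounded. On $E_1$ we have $h=h_1$, so
$$E_1^2h^a\ell^b=E_1\big(h_1-(\ell-2E_0)\big)h_1^a\ell^b .$$
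Now $0\le E_1\le E_0$, and the nef classes $\ell$ and $\ell-2E_0$ add up to $2\xi$. So this number is at most $C\max_a I_a$ in absolute value.

(2) Put $\tau'=\tau-\tau^{0,0}$. We claim that the $L^2$-norm of $e_1\tau'$ stays bounded as $r\to\infty$, with $\epsilon$ fixed.

Let $\zeta_i$ be local equations of the components of $E_1$. By (4), $|\tau'|=O(|\prod\zeta_i|)$. The form $e_1$ is bounded outside the shell $\{-r-2\le u\le-r\}$, and it is $O(1+\sum|d\log\zeta_i|^2)$ on the shell. When the other variables are fixed, $\zeta_i$ ranges in the shell over an annulus of bounded modulus. The integral of $|\zeta_i|^2|d\log\zeta_i|^4$ over such an annulus is bounded, in both the Euclidean and the Poincaré metric. This proves the claim.

The supports shrink to a set of measure zero, so $e_1\tau'$ tends weakly to zero. Thus the harmonic representative of $e$ is a weak limit of harmonic projections of the forms $e_1\tau^{0,0}$. Hence it has type $(1,1)$.

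Finally, $\bar H^0=0$. Indeed, a flat section of pure type has constant norm, and $M$ has infinite volume. So $e$ is primitive, and
$$(2m-2)!\,\|e\|_H^2=-\int_Me_1^2H^{2m-2}\le C.\qquad∎$$

### 5.3. The correspondence

Put $k=m+i<m$. Let $\delta_U$ be the dimension of the image in Theorem 1.7, and assume $\delta_U>0$.

**Proposition 5.2.** *There are a number $\delta'\ge\delta_U/2$ and a smooth closed $\mathbb W$-valued $L^2$-form $\kappa$ of degree $2m$ on $W^\circ$, supported over a compact subset of $U$, such that*
$$\int_\Delta\operatorname{tr}\kappa=\delta',\qquad\|[\kappa]\|^2_{a\omega_1+b\omega_2}=(a/b)^{m-k}\delta'\quad(a,b>0).$$

*Proof.* By [CKS, KK], the sheaves of $\mathbb V$-valued forms that are locally $L^2$ for $\omega$, together with their differentials, form a fine resolution of $IC(\mathbb V)[-m]$. Tensor this resolution with $\mathcal L^\phi$. We see that every class in $H^i(S,IC(\mathbb V)\otimes\mathcal L^\phi)$ is represented by a closed $L^2$-form of degree $k$ on $U_0^\phi$. Let $\mathcal H$ be the space of harmonic such forms.

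Choose a finite free $\mathbb C\Gamma$-complex $C^\bullet$ with a quasi-isomorphism $\iota$ to the compactly supported smooth $\mathbb V^\vee$-valued forms on $U^\phi$. Let $\mathcal Z$ be the space of cocycles in the $\ell^2$-completion of $C^{2m-k}$. Define
$$\Phi:\mathcal H\to\mathcal Z^*,\qquad\Phi(\alpha)(c)=\int\alpha\wedge\iota(c).$$
For a closed $L^2$-form $\alpha$, this pairing depends only on its harmonic part. By Poincaré duality, it determines the class of $\alpha$ in the reduced cohomology of $U$. So $\Phi$ has rank at least $\delta_U$.

By the spectral theorem there is a bounded equivariant map $\Psi:\mathcal Z^*\to\mathcal H$ such that $\Pi=\Psi\Phi$ is an orthogonal projection of trace $\delta'\ge\delta_U/2$.

Let $c_j$ be a $\mathbb C\Gamma$-basis of $C^{2m-k}$, with coordinate functionals $c_j^*$. Put $\alpha_j=\Psi(c_j^*|_{\mathcal Z})$ and $\beta_j=\iota(c_j)$, and define
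$$\kappa=\sum_j\sum_{g\in\Gamma}g\alpha_j\boxtimes g\beta_j .$$
The sum is uniformly locally finite. So $\kappa$ is a smooth $L^2$-form on $W^\circ$ with the required support.

It is closed in the first variable. For fixed $x_1$, the vector $(g\alpha_j(x_1))_{g,j}$ represents a bounded functional on $\mathcal Z^*$, so it lies in $\mathcal Z$. Hence $\kappa$ is also closed in the second variable. Moreover,
$$\int_\Delta\operatorname{tr}\kappa=\sum_j\int\alpha_j\wedge\beta_j=\operatorname{Tr}_\Gamma(\Phi\Psi)=\delta'.$$

For a product metric, the harmonic projection is the product of the harmonic projections of the two factors. So the harmonic part of $\kappa$ is the Schwartz kernel of $\Pi$. Its squared norm for $\omega_1+\omega_2$ is $\operatorname{Tr}_\Gamma\Pi=\delta'$. It has degree $k$ in the first variable and $2m-k$ in the second, which gives the stated scaling. ∎

### 5.4. The inequality

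*Proof of Theorem 1.7.* Let $A\ge1$, and put
$$w=A\omega_2,\qquad v=A^m\int_{U_0}\omega^m,\qquad\Omega=\epsilon\omega_1+(A_0+A)\omega_2,\qquad\Omega_t=\Omega+t\theta .$$
Then $\Omega_1=H+w$, and the hypotheses of Proposition 3.1 hold on $M$. We pull $\kappa$ back to $M$ and use the same letter for its class. Put $c=\delta'/\operatorname{rank}\mathbb V$.

*Step 1.* We claim that in $\bar H^*(M,\mathbb W)$,
$$\theta\kappa=-\frac cv\,w^me,\qquad\theta\,\Omega\kappa=0. \tag{5}$$

We have $\theta+e_1=dd^c(\psi-\chi(u+r))$. The function in brackets is smooth over $U$ and has bounded differential on the support of $\kappa$. So we may replace $\theta$ by $-e_1$ in (5).

Since $\mathbb V$ is irreducible, the trace identifies $H_c^{2m}(U,\operatorname{End}\mathbb V)$ with $\mathbb C$. Thus $\kappa|_\Delta$ is cohomologous to $c\mu\cdot\mathrm{id}$, where $\mu$ is a compactly supported top form on $U$ with integral $1$. Contracting the fibres of $\mathcal N$, we find that
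$$e_1\kappa-c\,(p_2^*\mu)\,e_1\tau \tag{6}$$
is the differential of a compactly supported form on the part of the blown-up $\mathcal N$ lying over $U$.

Also, $w^m/v-p_2^*\mu$ is the differential of a bounded form. This proves the first identity. The second follows in the same way, because $\Omega\kappa$ restricts to zero on $\Delta$ for reasons of degree.

*Step 2.* Let $\kappa^0$ be the $(m,m)$-component of the class $\kappa$. We claim that
$$|\mathsf Q(\kappa^0,\kappa^0)|\le\epsilon\delta',\qquad\|\Omega\kappa^0\|^2_{\Omega_1}\le C\epsilon\delta'. \tag{7}$$

Let $\beta$ be a smooth compactly supported form on $W^\circ$. As $t\to0$, the $L^2$-norm of $\kappa+d\beta$ for $\Omega_t$ tends to its $L^2$-norm for $\Omega$. On a compact subset of $M$ this follows from dominated convergence, since $\Omega_t\ge(1-t)\Omega$. On the rest of the support of $\kappa$, the form $\theta$ is bounded by a multiple of $\Omega$.

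Taking the infimum over $\beta$ and using Proposition 5.2, we get
$$\limsup_{t\to0}\|\kappa\|^2_{\Omega_t}\le\epsilon\delta'.$$
The same argument gives $\limsup_{t\to0}\|\Omega\kappa\|^2_{\Omega_t}\le C\epsilon\delta'$.

Neither $\kappa^0$ nor $\mathsf Q$ depends on $t$, so (2) gives the first inequality in (7). The second follows from (5) and Proposition 3.1, applied to $\Omega\kappa$.

*Step 3.* Define
$$q=\sum_{a=0}^{m-1}w^{m-1-a}(-H)^a,\qquad x=\kappa^0+\frac cv\,qe\ \in\bar H^{m,m}.$$
We have $\Omega_1q=w^m-(-H)^m$. Since $e$ has type $(1,1)$, the first identity in (5) also holds for $\kappa^0$. Hence
$$\Omega_1x=\Omega\kappa^0-\frac cv(-H)^me .$$
By (7) and Propositions 3.2 and 5.1,
$$\|\Omega_1x\|^2_{\Omega_1}\le C\epsilon\delta'+CA^{m-1}\frac{c^2}{v^2}. \tag{8}$$

We now compute $\mathsf Q(x,x)$. On a fibre $\mathbb P^{m-1}$ of $E_1$ over $U$, the classes of $H$ and $-e_1$ are both the hyperplane class. By (6),
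$$\mathsf Q(\kappa^0,qe)=\mathsf Q(\kappa,qe)=(-1)^{m-1}c .$$
We have $w^{m+1}=0$. The term of $q^2$ containing $w^m$ is $(m-1)w^m(-H)^{m-2}$, and it is absent if $m=1$. By Proposition 5.1, the terms with lower powers of $w$ contribute $O(A^{m-1})$. So
$$\mathsf Q(qe,qe)=\int_Mq^2e_1^2=(-1)^{m-1}(m-1)v+O(A^{m-1}).$$
Together with (7), this gives
$$(-1)^m\mathsf Q(x,x)\le\epsilon\delta'-(m+1)\frac{c^2}v+CA^{m-1}\frac{c^2}{v^2}.$$

Comparing with (2) and (8), we obtain
$$\frac{c^2}v\Big(m+1-\frac{CA^{m-1}}v\Big)\le C\epsilon\delta'.$$
Since $v$ is a fixed positive multiple of $A^m$, we can fix $A$, independently of $\epsilon$, so that the bracket is at least $1$. As $c=\delta'/\operatorname{rank}\mathbb V$, we get $\delta_U\le2\delta'\le C'\epsilon$ with $C'$ independent of $\epsilon$. Taking $\epsilon$ small proves the theorem. ∎

## 6. Projective varieties and the Decomposition Theorem

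*Proof of Theorem 1.4.* We prove the following statement by induction on $m$.

> Let $g:Y\to S$ be a morphism from a smooth connected projective variety to an irreducible projective variety of dimension at most $m$. Then $Y$ is good for every sequence $\rho_\nu\to\phi$ on $\pi_1(S)$.

This implies the theorem. For the second assertion, take $Y$ to be a resolution of $X$. Then $IC_X$ is a shifted summand of $Rg_*\mathbb C_Y$ by the Decomposition Theorem [BBD].

The case $m=0$ is clear, since the local systems are trivial. Let $m\ge1$. We may replace $Y$ by any smooth projective variety that surjects onto it. So we may assume that $g$ is surjective, that $S$ is smooth of dimension $m$, and that $g$ is smooth over the complement $U_0$ of a simple normal crossing divisor.

Suppose first that $\phi$ is not generically large. Take $S',T,a,b,c$ as in Proposition 2.3. Since $\pi_1(S')$ is finitely generated, we also have $\rho_\nu\circ a_*=\rho_\nu\circ(cb)_*$ for $\nu$ large. Let $Y'$ be a resolution of a component of $Y\times_SS'$ dominating $Y$. On $Y'$ these local systems are pulled back from $T$. By induction $Y'$ is good, and hence so is $Y$.

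Suppose now that $\phi$ is generically large. By the Decomposition Theorem it suffices to show that
$$P=\bigoplus_j{}^p\mathcal H^j(Rg_*\mathbb C_Y)$$
is good. This perverse sheaf is the sum of the intersection complexes of the variations $R^jg_*\mathbb C|_{U_0}$ and of a summand supported outside $U_0$.

Fix $i<0$ and $\delta>0$. By Theorem 1.7 there is a dense open set $U\subset U_0$ such that the restriction of $H^i(S,P\otimes\mathcal L^\phi)$ to $U$ has rank at most $\delta$. Choose a modification $Y'\to Y$, with induced map $g':Y'\to S$, such that the preimage of $S\setminus U$ is a simple normal crossing divisor $\bigcup D_a$. The image of each $D_a$ in $S$ has dimension less than $m$. So each $D_a$ is good by induction.

Now $P$ is a direct summand of a finite sum of shifts of $Rg'_*\mathbb C_{Y'}$. Compose the Gysin morphisms $Rg'_*\mathbb C_{D_a}[-2]\to Rg'_*\mathbb C_{Y'}$ with the projection to $P$. This gives a morphism $Q\to P$ with $Q$ good. By Proposition 2.2, its cokernel on $H^i(S,-\otimes\mathcal L^\phi)$ has dimension at most $\delta$.

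As $\delta$ is arbitrary, Proposition 2.1 and (1) show that the rank of $d_P^i$ converges for every $i<0$. Thus $b_i(P,\rho_\nu)\to b_i(P,\phi)$ for $i<0$. Since $P$ is real and self-dual, $b_i=b_{-i}$ for every tracial representation, which gives convergence for $i>0$. The Euler characteristic does not depend on the representation, which gives convergence for $i=0$. ∎

*Proof of Corollary 1.5.* Suppose there are $\delta>0$, covers $\phi_\nu$ and numbers $\lambda_\nu\to0$ with $F_i^{\phi_\nu}(\lambda_\nu)\ge\delta$. The space of normal subgroups of $\pi_1(X)$ is compact, so we may assume that $\phi_\nu\to\phi$ for some $\phi$. The spectral measures converge weakly. Hence for each $\lambda>0$,
$$b_i(X,\phi)+F_i^\phi(\lambda)\ \ge\ \limsup_\nu\big(b_i(X,\phi_\nu)+F_i^{\phi_\nu}(\lambda)\big)\ \ge\ b_i(X,\phi)+\delta,$$
where the last step uses Theorem 1.4. This is impossible, since $F_i^\phi(\lambda)\to0$ as $\lambda\to0$. ∎

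*Proof of Corollary 1.8.* Let $\Gamma=\lim\Gamma_\nu$. Since $\pi_1(X)$ is finitely presented, for $\nu$ large the words defining $\phi$ also define homomorphisms $\phi_\nu:\pi_1(X)\to\Gamma_\nu$, and $\phi_\nu\to\phi$. By Theorem 1.4, $b_i(X,\phi)$ is a limit of integers. ∎
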